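\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\I}{\mathbb I}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[A Hamilton-Ivey Estimate]{A Hamilton-Ivey Estimate for Ricci Flows with Small Weyl Tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a Hamilton-Ivey pinching estimate for the curvature operator
of complete Ricci flows of large dimension $n$ with $|W|\le cR/n$,
where $c$ is an absolute constant. No curvature bound is assumed, and
the order $R/n$ is optimal. On a closed manifold the hypothesis follows
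from an open condition on the initial metric. This condition is stable
under surgeries on spheres of dimension up to a fixed fraction of $n$,
and it allows every finitely presented fundamental group. All
singularity models of such flows have nonnegative curvature operator.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g(t))$ be a solution of the Ricci flow
$\partial_tg=-2\Ric$. We call it complete if every $g(t)$ is complete.
We denote by $R$ the scalar curvature, by $W$ the Weyl tensor, and by
$\nu$ the least eigenvalue of the curvature operator. Norms are full
tensor norms, so that $|W|^2=\sum W_{ijkl}^2$.

In dimension 3, Hamilton \cite{Ha95} and Ivey \cite{Iv} showed that the
negative part of $\nu$ is of lower order than $R$ where the curvature
is large. It follows that all singularity models have nonnegative
curvature, which is the starting point of their analysis. Chen
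\cite{Chen} localized the estimate, so that it needs no curvature
bound. In dimension $n\ge4$ the estimate is false in general, and one
would like to know which curvature conditions restore it.

Two such conditions have been studied. The first is $W=0$. In this
case Zhang proved a Hamilton-Ivey type estimate, and from a local
version of it he derived the following result.

\begin{theorem}[Zhang \cite{Zh}]
A complete gradient shrinking soliton with $W=0$ has nonnegative
curvature operator, and is a finite quotient of $\mathbb R^n$,
$S^{n-1}\times\mathbb R$ or $S^n$.
\end{theorem}

The condition $W=0$ is not preserved by the flow, so it has to be
assumed at all times. The second condition, positive isotropic
curvature, is preserved. For it, pinching estimates were proved by
Hamilton \cite{Ha97} when $n=4$, by Brendle \cite{Br} when $n\ge12$,
and by Brendle-Tsiamis \cite{BT} in all dimensions; see \cite{Cho} for
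intermediate results. Cho-Li \cite{CL} treated ancient solutions
without a curvature bound.

Both conditions exclude the cylinders $S^{n-j}\times\mathbb R^j$ with
$2\le j\le n-2$, and so they exclude the singularities that correspond
to surgeries other than connected sums. In mean curvature flow, by
contrast, the convexity estimate of Huisken-Sinestrari \cite{HS} allows
all cylinders. To our knowledge, no Hamilton-Ivey estimate was known on
an open set of curvature tensors containing even
$S^{n-2}\times\mathbb R^2$. We prove one that allows $j$ to be as large
as a fixed fraction of $n$.

\begin{theorem}\label{main}
There are absolute constants $c>0$ and $n_0$ with the following
property. Let $n\ge n_0$ and $\Lambda\ge0$, and let $(M^n,g(t))$,
$t\in(0,T]$, be a complete Ricci flow, not necessarily of bounded
curvature, with
\begin{equation}\label{hyp}
|W|\le c\,\frac Rn+\frac{\Lambda}{t}.
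\end{equation}
Then there is a constant $C$, depending only on $n$ and $\Lambda$, such
that
$$R\ge\frac1C\,(-\nu)\log(-\nu t)\qquad\text{whenever }-\nu t\ge C.$$
\end{theorem}

\begin{corollary}\label{ancient}
Every complete ancient solution of dimension $n\ge n_0$ with
$|W|\le cR/n$ has nonnegative curvature operator.
\end{corollary}

On a closed manifold it is enough to make an assumption on the initial
metric. Let $\Rm^\circ$ be the curvature tensor minus its constant
curvature part.

\begin{theorem}\label{closed}
Let $(M^n,g_0)$, $n\ge n_0$, be a closed manifold with $R>0$ and
\begin{equation}\label{init}
|\Rm^\circ|\le c\,\frac Rn .
\end{equation}
Then the Ricci flow starting from $g_0$ satisfies $|W|\le cR/n$, and
hence the estimate of Theorem \ref{main}, as long as it exists. In
particular, every complete blow-up limit at the singular time has
nonnegative curvature operator.
\end{theorem}

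Condition \eqref{init} is the pinching condition of Huisken's sphere
theorem \cite{Hu}, except that his constant tends to zero as
$n\to\infty$. With a fixed constant, the class of manifolds is much
larger. For large $n$ it is closed under surgeries on spheres of
dimension up to a fixed fraction of $n$, and every finitely presented
group occurs as a fundamental group. On the other hand, Corollary
\ref{ancient} is false if $c$ is replaced by a large absolute constant,
so the order $R/n$ cannot be improved. These facts are verified at the
end of the paper. The constants $c^{-1}$ and $n_0$ given by the proof
are very large. We make no claim in low dimensions, and we do not
construct a flow with surgery.

The proof does not work with $\nu$ directly. We introduce a convex cone
$\K$ of curvature tensors in which each row $\Rm(v,\cdot,\cdot,\cdot)$
is controlled by $\Ric(v,v)$. We show that the curvature is pinched
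towards $\K$, and that for the tensors of $\K$ which occur, the
reaction term in the evolution equation is a nonnegative operator. The
cylinders lie on the boundary of $\K$. To enlarge $\K$ we use the
linear transformations of B\"ohm-Wilking \cite{BW}, with negative
parameters. The localization, and the induction which improves the
pinching step by step, follow Chen \cite{Chen} and Zhang \cite{Zh}; see
also \cite{CL}. The invariant quadratic cone used for Theorem
\ref{closed} is of a kind that goes back to \cite{Hu} and, in large
dimensions, to B\"ohm and Wilking (see \cite{Wi}). We claim no novelty
for that ingredient.

The rest of the paper has two sections. Section 2 contains three
algebraic lemmas. In Section 3 we combine them with a local maximum
principle and prove the results stated above.

\section{Some Algebraic Lemmas}

We use small absolute constants $\delta$ and $\eta$. We choose $\delta$
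first, then $\eta$ small in terms of $\delta$, and finally $c$ small and
$n_0\ge\eta^{-2}$ large. We always assume $n\ge n_0$. \emph{The
constants implied by $O(\cdot)$ are independent of $n$, $\delta$ and
$\eta$.} Repeated indices are summed, $g$ is the identity matrix, and
$\|\cdot\|$ is the operator norm of a matrix.

For symmetric matrices $A,B$ put
$$(A\wedge B)_{ijkl}=A_{ik}B_{jl}-A_{il}B_{jk}-A_{jk}B_{il}+A_{jl}B_{ik},
\qquad G_A=\tfrac12A\wedge A,\qquad \I=G_g.$$
Let $S$ be an algebraic curvature tensor on $\mathbb R^n$. It acts as a
self-adjoint operator on matrices by $S(Y)_{jl}=S_{ijkl}Y_{ik}$. We
write $S(X,Y)=\la S(X),Y\ra$, so that $\la S,A\wedge B\ra=4S(A,B)$.
Put $\Ric=S(g)$ and $\rho=R/n$, and let $Y^\circ$ be the trace-free
part of a matrix $Y$. Then
\begin{equation}\label{dec}
\begin{gathered}
S=\frac{\rho}{n-1}\I+S^\circ,\qquad S^\circ=\frac{\Ric^\circ\wedge g}{n-2}+W,\\
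|S|^2=\frac{2n\rho^2}{n-1}+\frac{4|\Ric^\circ|^2}{n-2}+|W|^2 .
\end{gathered}
\end{equation}
We call $S$ \emph{pinched} if $\rho>0$ and $|S^\circ|\le\eta\rho$. In
this case $|\Ric^\circ|\le\eta\sqrt n\,\rho$.

In moving frames \cite{Ha86}, the curvature of a Ricci flow satisfies
$(\partial_t-\Delta)\Rm=Q(\Rm)$, where
$$Q(S)_{ijkl}=S_{ijpq}S_{klpq}+2S_{ipkq}S_{jplq}-2S_{iplq}S_{jpkq}.$$
A prime denotes the derivative along the ODE $S'=Q(S)$. Recall that
$\Ric'=2S(\Ric)$ and $\rho'=2|\Ric|^2/n\ge2\rho^2$. Recall also that
the trilinear form $\la Q(S_1,S_2),S_3\ra$, obtained by polarizing $Q$,
is symmetric \cite{Hu,BW}.

For a vector $v$, the \emph{row} $S_v$ is the 3-tensor
$(S_v)_{jkl}=v_iS_{ijkl}$. For a vector $\xi$ and a symmetric matrix
$A$ put $(\xi\wedge A)_{jkl}=\xi_kA_{jl}-\xi_lA_{jk}$. Then
$(A\wedge B)_v=Av\wedge B+Bv\wedge A$. If $U$ is a 3-tensor, skew in
its last two indices, its trace-free part $U^\circ$ is its component
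orthogonal to all $\xi\wedge g$. We write $S_v^\circ$ for
$(S_v)^\circ$, so that
\begin{equation}\label{row}
S_v=S_v^\circ+\frac{\Ric(v)\wedge g}{n-1},\qquad
|S_v|^2=|S_v^\circ|^2+\frac{2|\Ric(v)|^2}{n-1}.
\end{equation}
We have $Q(S)_v=\M S_v$, where $\M$ is the self-adjoint operator
\begin{equation}\label{M}
(\M U)_{jkl}=U_{jpq}S_{klpq}+2U_{pkq}S_{jplq}-2U_{plq}S_{jpkq}.
\end{equation}
Suppose that $\rho=O(1)$ and $|S^\circ|=O(\eta)$. Inserting
\eqref{dec}, we get
\begin{equation}\label{small}
|(\M U)^\circ|=O(\eta)|U|,\qquad |S(Y)|=O(\eta)|Y|\quad\text{if }\tr Y=0.
\end{equation}

The first lemma will show that no row can remain much larger than the
average row. Put
$$\Phi=\Big(\frac3n|\Ric|^2-|S|^2\Big)^{1/2}.$$
If $S$ is pinched, then $\Phi=(1+O(\eta))\rho$ by \eqref{dec}.

\begin{lemma}\label{rows}
Let $S$ be pinched.

(i) We have $(|S|/|\Ric|)'\le0$.

(ii) If $v$ maximizes $|S_v|$ among unit vectors and
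$\sqrt n\,|S_v|\ge11\Phi$, then $(|S_v|/\Phi)'<0$.
\end{lemma}

\begin{proof}
We first approximate $S$ by a tensor $G_h$. Scale so that $R=n-1$, and
let $h_0=g/\sqrt n$. Then $|S-G_{h_0}|\le\eta$. If $e$ is symmetric
and $|e|\le\frac14$, then
$$|G_{h_0+e}-G_{h_0}|\ge|h_0\wedge e|-|G_e|
\ge2\sqrt{1-2/n}\,|e|-\sqrt2\,|e|^2\ge|e|.$$
So a minimizer $h$ of $|S-G_h|$ on the ball $|h-h_0|\le\frac14$
satisfies $|h-h_0|\le2\eta$, and it is a critical point. After
rescaling once more we have
$$S=G_h+Z,\qquad Z(h)=0,\qquad |h|=1,\qquad |h-h_0|+|Z|=O(\eta).$$
In particular $\|h\|=O(\eta)$ and $\Phi=1+O(\eta)$. Put
$$\mu=\tr h^3,\qquad N=h^2-\mu h,\qquad\sigma=1-\mu^2,\qquad d^2=|N|^2+|Z|^2.$$
The matrix $N$ is orthogonal to $h$, and
$h(h-h_0)=N+(\mu-n^{-1/2})h$. Hence
\begin{equation}\label{N}
|N|+|\mu-n^{-1/2}|=O(\eta\|h\|).
\end{equation}
The eigenvalues $h_i$, taken with weights $h_i^2$, have mean $\mu$ and
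variance $|N|^2$. Therefore
$$\tr h^4=\mu^2+|N|^2,\qquad \tr h^6=\mu^4+O(\eta^2|N|^2).$$

(i) We have $|S|^2=2\sigma-2|N|^2+|Z|^2$. A computation in an
eigenbasis of $h$ gives $Q(G_h)=2G_h+2G_{h^2}-2h\wedge h^3$. Using
$Z(h)=0$, we obtain
\begin{align*}
\la Q(G_h),G_h\ra&=4(1+\mu^2-3\tr h^4+\tr h^6),&
\la Q(G_h),Z\ra&=4Z(N,N),\\
\la Q(Z),G_h\ra&=O(\|h\|^2|Z|^2),&
\la Q(Z),Z\ra&=O(|Z|^3).
\end{align*}
By the symmetry of the trilinear form,
$\la Q(S),S\ra=4\sigma^2-12|N|^2+O(\eta d^2)$. Thus
\begin{equation}\label{rateS}
(\log|S|)'=2\sigma-4|N|^2-|Z|^2+O(\eta d^2).
\end{equation}

Next, $\Ric=(\tr h-\mu)h-N+Z(g)$. The matrix $Z(g)=\sqrt n\,Z(h_0-h)$
is orthogonal to $h$ and has norm $O(\eta\sqrt n\,|Z|)$. Since
$\tr h=(1+O(\eta))\sqrt n$, it follows that $\Ric$ is a multiple of
$h+y$, where $y\perp h$ and $|y|=O(\eta d)$. From $S(h)=h-h^3$ we get
$$S(h,h)=\sigma-|N|^2,\qquad S(h,y)=-\la(h+\mu g)N,y\ra,$$
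and clearly $S(y,y)=O(|y|^2)$. Hence
\begin{equation}\label{rateRic}
(\log|\Ric|)'=\frac{2S(\Ric,\Ric)}{|\Ric|^2}=2\sigma-2|N|^2+O(\eta d^2).
\end{equation}
Comparing \eqref{rateS} and \eqref{rateRic} proves (i). Since
$|S|^2/\Phi^2=2+O(\eta)$, we also find
\begin{equation}\label{ratePhi}
(\log\Phi)'=(\log|\Ric|)'+\frac{|S|^2}{\Phi^2}\Big(\log\frac{|\Ric|}{|S|}\Big)'
=2\sigma+(2+O(\eta))d^2\ge2\sigma .
\end{equation}

(ii) Put $\tau=|S_v|$ and $\xi=hv$. For every vector $w$, the
decomposition $S_w=hw\wedge h+Z_w$ is orthogonal, because
$(Z_w)_{jkl}h_{jl}=0$. Moreover
$|hw\wedge h|^2=2|hw|^2-2|h^2w|^2$. Since $v$ is a maximizer,
$$\|h\|\le\tau,\qquad |Z_w|\le\tau|w|,\qquad 10n^{-1/2}\le\tau=O(\eta).$$
By \eqref{ratePhi}, it suffices to prove that
$\la\M S_v,S_v\ra<2\sigma\tau^2$.

From \eqref{M} we have $\M(\xi\wedge h)=2\xi\wedge(h-h^3)+2E$, where
$$E_{jkl}=\xi_ph_{jq}S_{klpq}-\xi_qh_{pk}S_{jplq}+\xi_qh_{pl}S_{jpkq},
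\qquad |E|\le3\tau^3 .$$
Using $(Z_v)_{jkl}h_{jl}=0$ again, we obtain
\begin{align*}
\la\M(\xi\wedge h),Z_v\ra&=O(\tau^3|Z_v|)=O(\eta)(\tau^4+|Z_v|^2),\\
\la\M Z_v,Z_v\ra&=O(\|h\|^2+|Z|)|Z_v|^2=O(\eta)|Z_v|^2 .
\end{align*}
Since $S(h^2)=\mu h-h^4+Z(N)$,
\begin{align*}
\la E,\xi\wedge h\ra&=2S(h^2)(\xi,\xi)-2S(h)(h\xi,\xi)\\
&=2\mu h(\xi,\xi)-2|h\xi|^2+2Z(N,\xi\otimes\xi).
\end{align*}
It follows that
\begin{multline*}
\tfrac14\big[\la\M(\xi\wedge h),\xi\wedge h\ra-2\sigma|\xi\wedge h|^2\big]\\
=-|N|^2|\xi|^2-(1+\mu^2)|h\xi|^2+|h^2\xi|^2+\mu h(\xi,\xi)+Z(N,\xi\otimes\xi).
\end{multline*}
By \eqref{N}, $|\mu|\le(\frac1{10}+O(\eta))\tau$ and
$|Z(N,\xi\otimes\xi)|\le|N|\tau^3=O(\eta\tau^4)$. Also
$|h\xi|\ge\la h\xi,v\ra=|\xi|^2$. Adding up, we get
$$\la\M S_v,S_v\ra-2\sigma\tau^2\le-4|\xi|^4-|Z_v|^2+\big(\tfrac25+O(\eta)\big)\tau^4 .$$
Finally, $\tau^2\le2|\xi|^2+|Z_v|^2$ and $|Z_v|\le1$ give
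$4|\xi|^4+|Z_v|^2\ge\tau^4/2$. So the right side is negative.
\end{proof}

We now define the cone $\K$. Consider a vector $v$, a 3-tensor
$X_{pkq}$ and a matrix $B$ of one of the following two types:

(a) $X$ is skew in $k,q$ and trace-free, and $B=|X|^2g/n$;

(b) the $n$ matrices $(X_{pkq})_{p,q}$ are trace-free and span a space
of dimension at most $\eta n$, and $B_{kl}=X_{pkq}X_{plq}$.

\noindent In both cases $B\ge0$ and $\tr B=|X|^2$. For a curvature
tensor $P$ with Ricci tensor $A$, put
$$\ell(P)=2\sqrt n\,\la P_v,X\ra-\delta\big(A(v,v)+\la A,B\ra\big).$$
Let $\mathcal L$ be the set of these linear functionals with
$|v|^2+|X|^2=1$. It is compact and $O(n)$-invariant. Define
$$\K=\{P:\ \ell(P)\le0\text{ for all }\ell\in\mathcal L\}.$$

A tensor of type (b) can be written as
$X_{pkq}=\sum_j(e_j)_k(Y_j)_{pq}$, with at most $\eta n$ orthonormal
vectors $e_j$ and trace-free matrices $Y_j$. So for both types
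\begin{equation}\label{trace}
|\la\xi\wedge g,X\ra|\le\sqrt{\eta n}\,|\xi||X| .
\end{equation}
In particular $\ell(\I)\le\sqrt\eta\,n-\delta(n-1)<0$, and $\I$ is an
interior point of $\K$.

Let $P\in\K$. Taking $X=0$ shows that $A\ge0$. Moreover,
\begin{equation}\label{K}
|P_v^\circ|^2\le\frac{\delta^2}{n}\rho(P)A(v,v),\qquad
\sum_j|P(v\otimes e_j)^\circ|^2\le\frac{\delta^2}{n}A(v,v)
\end{equation}
for any family of at most $\eta n$ vectors $e_j$ which are orthonormal
\emph{with respect to $A$}. To see this, take $X$ to be a multiple of
$P_v^\circ$, or of $\sum_j(e_j)_k(P(v\otimes e_j)^\circ)_{pq}$, and
optimize the multiple. Note that $P_w=0$ if $Aw=0$.

We call $S$ \emph{admissible} if it is pinched and
$\|\Ric\|\le13\rho$. If $S$ is admissible, then so is $S+s\I$ for
every $s\ge0$.

\begin{lemma}\label{positive}
If $S\in\K$ is admissible, then $Q(S)$ is a nonnegative operator on
2-forms.
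\end{lemma}

\begin{proof}
After adding a small multiple of $\I$ and scaling, we may assume that
$\rho=1$ and that $A=\Ric$ is diagonal with entries $a_i>0$. Fix a
2-form $\omega$. For curvature tensors $Z,\tilde Z$ put
$$\mathcal B(Z,\tilde Z)=\omega_{ij}\omega_{kl}Z_{ipkq}\tilde Z_{jplq},\qquad
[Z]^2=\max_{A(v,v)=1}\sum_k\frac{|Z(v\otimes e_k)|^2}{a_k},$$
where $\{e_k\}$ is the standard basis. Then
$Q(S)_{ijkl}\omega_{ij}\omega_{kl}\ge4\mathcal B(S,S)$. Let
$|\omega|_A^2=\sum a_ia_j\omega_{ij}^2$. Since
$$\mathcal B(Z,\tilde Z)=\sum_{j,k,p,q}
\Big(\sqrt{a_j/a_k}\sum_i\omega_{ij}Z_{ipkq}\Big)
\Big(\sqrt{a_k/a_j}\sum_l\omega_{kl}\tilde Z_{lqjp}\Big),$$
the Cauchy-Schwarz inequality gives
\begin{equation}\label{CS}
|\mathcal B(Z,\tilde Z)|\le[Z]\,[\tilde Z]\,|\omega|_A^2 .
\end{equation}

Write $S=G+Z$ with $G=G_A/(n-1)$. Since $\|A\|\le13$ and $|A|^2\ge n$,
we have $[G]=O(n^{-1/2})$ and
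$$\mathcal B(G,G)=\frac1{(n-1)^2}\sum_{i,j}a_ia_j\omega_{ij}^2\big(|A|^2-a_i^2-a_j^2\big)
\ge\frac{|\omega|_A^2}{2n}.$$

We claim that $[Z]=O(\delta n^{-1/2})$. Let $A(v,v)=1$, so that
$|Av|=O(1)$. By \eqref{row} and \eqref{K}, the row
$$Z_v=S_v^\circ-\frac{Av\wedge A^\circ}{n-1}$$
has norm $O(\delta n^{-1/2})$. This controls the terms with
$a_k\ge\frac12$ in the definition of $[Z]$. The number of indices with
$a_k<\frac12$ is at most $4|A^\circ|^2\le4\eta^2n\le\eta n$. For these
indices we write
$$Z(v\otimes e_k)=S(v\otimes e_k)^\circ+A(v,e_k)\Big(\frac gn-\frac A{n-1}\Big)
+\frac{a_k\,e_k\otimes Av}{n-1}.$$
By \eqref{K}, the first term contributes $O(\delta^2/n)$ to $[Z]^2$.
The second contributes $O(\eta^2/n)$, because
$\sum_kA(v,e_k)^2/a_k=1$. The third contributes $O(\eta^2/n)$, because
there are at most $4\eta^2n$ such indices. This proves the claim.

By \eqref{CS}, we conclude that
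$\mathcal B(S,S)\ge(\frac12-O(\delta))|\omega|_A^2/n\ge0$.
\end{proof}

Let $\lambda_0=1/15$. For $\lambda\in[\lambda_0,1]$ put
$$b=\frac{\lambda-1}{n-2},\qquad 2a=2b+(n-2)b^2=\frac{\lambda^2-1}{n-2},\qquad
\kappa=1+2(n-1)a.$$
Then $a,b\le0$ and $\lambda^2/2\le\kappa\le\lambda^2$. Define
$$L_\lambda S=\frac1\kappa\,\frac{\rho}{n-1}\I+\frac1\lambda\,\frac{\Ric^\circ\wedge g}{n-2}+W .$$
This is the inverse of the map $l_{a,b}$ of B\"ohm and Wilking, and
$L_1$ is the identity. Let $P=L_\lambda S$, and let $A$ be the Ricci
tensor of $P$. With our conventions and our choice of $a$, the
algebraic identity \cite[Theorem 2]{BW} reads
\begin{equation}\label{BW}
\begin{split}
L_\lambda Q(S)={}&Q(P)+2a\,A\wedge A+2b^2(A^\circ)^2\wedge g\\
&+\frac{b^2\big((1+\lambda)^2-2\kappa\big)}{n\kappa}\,|A^\circ|^2\,g\wedge g .
\end{split}
\end{equation}

\begin{lemma}\label{cone}
Let $S$ be admissible.

(i) If $\sqrt n\,|S_v^\circ|\le\sqrt\eta\,\rho|v|$ for all $v$, then
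$L_{\lambda_0}S\in\K$.

(ii) If $\lambda\in[\lambda_0,1]$ and $L_\lambda S\in\K$, then for all
$\ell\in\mathcal L$
$$\ell(L_\lambda Q(S))\le-\frac{\delta}{2n}(1-\lambda)^2\rho^2 .$$
\end{lemma}

\begin{proof}
Scale so that $\rho=1$, and let $P=L_\lambda S$. Then
$A=g/\kappa+\Ric^\circ/\lambda$, and
$$1\le\rho(P)=\kappa^{-1}=O(1),\quad |P^\circ|=O(\eta),\quad
\|A\|=O(1),\quad |A^\circ|=O(\eta\sqrt n).$$
Let $\ell\in\mathcal L$ be given by $(v,X,B)$, and put
$u=A(v,v)+\la A,B\ra$.

(i) Here $A\ge(15^2-15\cdot14)g\ge g$, so $u\ge1$. We have
$$P_v^\circ=S_v^\circ+\frac{14}{n-2}(v\wedge\Ric^\circ)^\circ,$$
so $\sqrt n\,|P_v^\circ|=O(\sqrt\eta)$. By \eqref{row} and
\eqref{trace}, $\ell(P)\le O(\sqrt\eta)-\delta<0$.

(ii) The last term of \eqref{BW} is a nonnegative multiple of $\I$, so
we may discard it. Let $V$ be the sum of the other three terms. We
claim that
\begin{align}
\Ric(V)&\ge A+\tfrac34nb^2g,\label{claim1}\\
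\sqrt n\,\la V_v,X\ra&=O(\sqrt\eta)(u+nb^2).\label{claim2}
\end{align}
Together these give $\ell(V)\le-\delta nb^2/2$, which implies (ii).

To prove \eqref{claim1}, note that \eqref{K}, applied with a single
vector, gives
$$|P(A^\circ)(w,w)|\le|P(w\otimes w)^\circ|\,|A^\circ|=O(\eta)A(w,w).$$
Since $1+2na=\kappa+2a$ and $a=O(1/n)$, it follows that
$$\Ric\big(Q(P)+2aA\wedge A\big)=\frac2\kappa(1+2na)A+2P(A^\circ)-4aA^2\ge\frac32A.$$
The Ricci tensor of $2b^2(A^\circ)^2\wedge g$ is at least
$nb^2(A^\circ)^2$. Now $nb^2\le\frac12$, and
$A+(A^\circ)^2\ge\frac34g$ because
$x+(x-\kappa^{-1})^2\ge\kappa^{-1}-\frac14$ for all real $x$. This
proves \eqref{claim1}.

We turn to \eqref{claim2}. The matrix $E=(A^\circ)^2$ satisfies
$\|E\|=O(1)$ and $|E|=O(\eta\sqrt n)$. By \eqref{trace},
$$\la(E\wedge g)_v,X\ra=\la Ev\wedge g+v\wedge E,X\ra=O(\sqrt{\eta n}).$$
This accounts for the term $nb^2$ in \eqref{claim2}. As
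$(A\wedge A)_v=2Av\wedge A$, it remains to show that
\begin{equation}\label{rest}
\la Q(P)_v,X\ra=O(\sqrt{\eta/n}\;u),\qquad
\la Av\wedge A,X\ra=O(\sqrt{\eta n}\;u).
\end{equation}
By \eqref{row} and \eqref{K}, every vector $w$ satisfies
\begin{equation}\label{Pw}
|Aw|^2=O(A(w,w)),\qquad |P_w|^2=O(A(w,w)/n).
\end{equation}

Case 1) $X$ is of type (a). Then $|X|^2\le u$. The first estimate in
\eqref{rest} follows from \eqref{small}, applied to $P$, and
\eqref{Pw}. The second follows from
$\la Av\wedge A,X\ra=\la Av\wedge A^\circ,X\ra$.

Case 2) $X$ is of type (b). Terms of $X$ whose middle factor lies in
$\ker A$ do not contribute to \eqref{rest}. So we may write
$X_{pkq}=\sum_j(e_j)_k(Y_j)_{pq}$, with at most $\eta n$ vectors $e_j$
that are orthonormal with respect to $A$, and with trace-free $Y_j$.
Then $\sum|Y_j|^2=\la A,B\ra\le u$ and $\sum|Y_j|\le\sqrt{\eta nu}$.
By \eqref{M},
$$|\la Q(P)_v,X\ra|\le2\sum_j|P(v\otimes e_j)|\,|P(Y_j)|+3\sum_j|P_v|\,|P_{e_j}|\,|Y_j| .$$
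The trace of $P(v\otimes e_j)$ is $A(v,e_j)$, so \eqref{K} gives
$\sum|P(v\otimes e_j)|^2\le2u/n$. Hence the first sum is
$O(\eta u/\sqrt n)$ by \eqref{small}. The second sum is
$O(\sqrt{\eta/n}\,u)$ by \eqref{Pw}. Finally,
$$\la Av\wedge A,X\ra=\sum_jA(v,e_j)\la A^\circ,Y_j\ra-\sum_jY_j(Ae_j,Av).$$
These two sums are $O(\eta\sqrt n\,u)$ and $O(\sqrt{\eta n}\,u)$. This
proves \eqref{rest} and the lemma.
\end{proof}

\section{The Proof of the Main Theorems}

By a \emph{gauge} we mean a function $F(S)=\max_\ell\ell(S)$, where
$\ell$ ranges over a compact $O(n)$-invariant set of linear functionals
on curvature tensors. We write $F'(S)$ for the maximum of $\ell(Q(S))$
over those $\ell$ with $\ell(S)=F(S)$. On a Ricci flow, $F$ and $F'$
are evaluated at $\Rm$. The next proposition is Chen's local maximum
principle \cite{Chen}. We include the proof because we need the
constant.

\begin{proposition}\label{max}
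Let $g(t)$, $t\in(0,T]$, be a complete Ricci flow, let $F$ be a gauge,
and let $\alpha,K>0$. If $F'\le-\alpha F^2$ wherever $F>K/t$, then
$F\le\max\{K,\alpha^{-1}\}/t$ everywhere.
\end{proposition}

\begin{proof}
Fix $x_0\in M$ and $0<t_1<t_0\le T$. By \cite[Lemma 8.3]{Pe} there are
$r_0,\beta>0$ such that $(\partial_t-\Delta)d_t(x_0,\cdot)\ge-\beta$ in
the barrier sense, wherever $d_t\ge r_0$ and $t\in[t_1,t_0]$. Let
$\varphi$ be a nonincreasing cutoff function, equal to $1$ on
$(-\infty,1]$ and to $0$ on $[2,\infty)$, with
$|\varphi''|+2(\varphi')^2/\varphi\le C_0$. For $D>r_0+\beta t_0$ put
$$\psi=\varphi\Big(\frac{d_t(x_0,\cdot)+\beta(t-t_1)}{D}\Big).$$
The function $(t-t_1)\psi F$ has compact support in
$M\times[t_1,t_0]$. Suppose that its maximum exceeds $K$. At a maximum
point we then have $F>K/t$. Choose there a functional $\ell$ with
$\ell(\Rm)=F$, and extend it by radial parallel transport in the moving
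frame. Then $\ell(\Rm)$ is a lower barrier for $F$, and
$(\partial_t-\Delta)\ell(\Rm)\le-\alpha F^2$ at the point. Hence
$$0\le\psi F+(t-t_1)\big(-\alpha\psi F^2+C_0D^{-2}F\big).$$
So the maximum is at most $\alpha^{-1}(1+C_0t_0D^{-2})$. Now let
$D\to\infty$ and then $t_1\to0$.
\end{proof}

Until the end of the proof of Theorem \ref{main}, all flows are
complete and satisfy \eqref{hyp}. The constants $C,C_i,K_i$ depend only
on $n$ and $\Lambda$.

\begin{proposition}\label{step}
(i) We have $|\Ric^\circ|\le2\sqrt n\,\rho+C/t$ and
$|\Rm|\le C\max\{\rho,1/t\}$.

(ii) Let $F$ be a gauge with $F(S)\le C|S|$, and let $K\ge1$ and
$\alpha>0$. Suppose that $F'\le-\alpha\rho^2$ wherever $t\rho\ge K$ and
$F>0$. Then $F\le C_1\max\{K,\alpha^{-1}\}/t$.
\end{proposition}

\begin{proof}
Let $x=|\Ric^\circ|$. From $\Ric'=2S(\Ric)$ and \eqref{dec} we get
\begin{equation}\label{x}
\frac{x'}2\le\frac{n-2}{n-1}\rho x+|W|x+\frac{2x^2}{n-2},\qquad
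\frac{\rho'}2=\rho^2+\frac{x^2}n .
\end{equation}
Let $F=x-2\sqrt n\,\rho$. Using $|W|\le|\rho|+\Lambda/t$ and
$2|\rho|x\le\sqrt n\rho^2+x^2/\sqrt n$, we find
$$\frac{F'}2\le-\sqrt n\,\rho^2-\frac{x^2}{2\sqrt n}+\frac{\Lambda x}{t}
\le-\frac{F^2}{8\sqrt n}+\frac{\sqrt n\,\Lambda^2}{t^2}.$$
By Proposition \ref{max}, $F\le C/t$. In particular $\rho\ge-C/t$.
Together with \eqref{hyp}, this proves (i).

For (ii), part (i) gives $F\le C_2\max\{\rho,1/t\}$. So wherever
$F>C_2K/t$ we have $t\rho>K$ and $F\le C_2\rho$. There
$F'\le-\alpha C_2^{-2}F^2$, and Proposition \ref{max} applies.
\end{proof}

\begin{proposition}\label{adm}
There is a constant $K_0\ge1$ such that, wherever $t\rho\ge K_0$, the
tensor $\Rm$ is admissible and $L_{\lambda_0}\Rm\in\K$.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the set of all limits of $\Rm/\rho$ along sequences
of flows, points and orthonormal frames with $t\rho\to\infty$. By
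Proposition \ref{step}(i), $\mathcal A$ is compact, and $\Rm/\rho$ lies
in any given neighborhood of $\mathcal A$ once $t\rho$ is large. On
$\mathcal A$ we have $\rho=1$ and $|W|\le c$.

\vskip 0.1cm\noindent{\bf Claim} \emph{Let $F_\theta$,
$\theta\in[\theta_0,\theta_1]$, be gauges whose defining sets of
functionals depend continuously on $\theta$. Suppose that
$F_{\theta_1}\le0$ on $\mathcal A$, and that $F_\theta'(S)<0$ whenever
$S\in\mathcal A$ and $F_\theta(S)=0$. Then $F_{\theta_0}\le0$ on
$\mathcal A$.}
\vskip 0.1cm

Indeed, the set of $\theta$ with $F_\theta\le0$ on $\mathcal A$ is
closed. Let $\theta$ belong to it. There are $\alpha,K>0$ such that,
for all $\tilde\theta$ near $\theta$, we have
$F_{\tilde\theta}'\le-\alpha\rho^2$ wherever $t\rho\ge K$ and
$F_{\tilde\theta}>0$. Otherwise a limit would give $S\in\mathcal A$
with $F_\theta(S)=0$ and $F_\theta'(S)\ge0$. By Proposition
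\ref{step}(ii), $tF_{\tilde\theta}$ is bounded above uniformly over all
flows, and so $F_{\tilde\theta}\le0$ on $\mathcal A$. Thus the set is
also open, and the claim follows.

First apply the claim to $F_\theta=x-\theta\sqrt n\,\rho$ with
$\theta\in[\eta/10,2]$. By Proposition \ref{step}(i), $F_2\le0$ on
$\mathcal A$. At a zero of $F_\theta$ in $\mathcal A$, \eqref{x} gives
$$\frac{F_\theta'}2\le x\Big(c+\frac{2\theta\sqrt n}{n-2}-\theta^2\Big)<0,$$
provided that $c\le\eta^2/200$ and $n_0$ is large. Hence
$x\le\eta\sqrt n/10$ on $\mathcal A$, and by \eqref{dec} we have
$|S^\circ|\le\eta/2$ there.

Next, \eqref{dec} shows that
$\Phi^2=\beta_1^2\rho^2-\beta_2|\Ric^\circ|^2-|W|^2$, with positive
constants $\beta_1,\beta_2$ depending on $n$. So
$$F_\theta(S)=\max_{|v|=1}\Big(\frac{n|S_v|^2}{\theta^2}+\beta_2|\Ric^\circ|^2+|W|^2\Big)^{1/2}-\beta_1\rho$$
is a gauge. On $\mathcal A$, the inequality $F_\theta\le0$ means that
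$\sqrt n\,|S_v|\le\theta\Phi$ for all unit $v$, and this holds for large
$\theta$. By Lemma \ref{rows}(ii), the claim applies with
$\theta_0=11$. Thus $\sqrt n\,|S_v|\le12|v|$ on $\mathcal A$.

Consequently, where $t\rho$ is large, $S=\Rm$ is pinched and satisfies
$\sqrt n\,|S_v|\le13\rho|v|$. By \eqref{row} it is admissible. At such
points, \eqref{small} shows that the gauge
$$F(S)=\sqrt n\max_{|v|=1}|S_v^\circ|-\tfrac12\sqrt\eta\,\rho$$
satisfies $F'\le(O(\eta)-\sqrt\eta)\rho^2$. By Proposition
\ref{step}(ii), $F\le C/t$. So Lemma \ref{cone}(i) applies when $t\rho$
is large enough.
\end{proof}

We now move $\lambda$ from $\lambda_0$ to $1$. Define the gauges
$$H_\lambda(S)=\max_{\ell\in\mathcal L}\frac{\ell(L_\lambda S)}{-\ell(\I)}
=\min\{s:\ L_\lambda S+s\I\in\K\}.$$
They satisfy $|H_\lambda(S)|\le C|S|$ and
$|H_\lambda(S)-H_{\tilde\lambda}(S)|\le C|\lambda-\tilde\lambda||S|$.

\begin{proposition}\label{induction}
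There is a constant $K_1\ge K_0$ such that, for every integer $m\ge1$,
$$H_1(\Rm)\le\frac{C|\Rm|}{m}+\frac{2^mK_1}{t}.$$
\end{proposition}

\begin{proof}
By Proposition \ref{step}(i), we can choose $K_1\ge K_0$ so that
$H_\lambda\le K_1/t$ for all $\lambda$ wherever $t\rho\le K_0$. Let
$\gamma\in(0,1]$ be a small constant depending only on $n$ and
$\Lambda$, and put
$$\varepsilon_m=\frac{1-\lambda_0}{1+\gamma m},\qquad\lambda_m=1-\varepsilon_m .$$
Then $\lambda_{m+1}-\lambda_m\le4\gamma\varepsilon_{m+1}^2$. It
suffices to prove that $H_{\lambda_m}\le2^mK_1/t$ for all $m\ge0$.

We argue by induction on $m$. The case $m=0$ follows from Proposition
\ref{adm}. Assume the estimate for $m$, and write
$\lambda=\lambda_{m+1}$, $\varepsilon=\varepsilon_{m+1}$ and
$H=H_\lambda$. Consider a point where $H>2^{m+1}K_1/t$. There
$t\rho>K_0$, so $\Rm$ is admissible. By the induction hypothesis,
$H\le2^mK_1/t+C\gamma\varepsilon^2\rho$. Hence
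$$0<H\le2C\gamma\varepsilon^2\rho .$$
The tensor $S=\Rm+\kappa H\I$ is admissible, and
$L_\lambda S=L_\lambda\Rm+H\I$ lies in $\K$. Moreover
$\rho(S)\ge\rho$ and $|Q(S)-Q(\Rm)|\le CH\rho$. So Lemma
\ref{cone}(ii) gives
$$H'\le-C_3^{-1}\varepsilon^2\rho^2+C_3H\rho\le-H^2,$$
provided that $\gamma$ is small. This choice of $\gamma$ does not
depend on $m$. By Proposition \ref{max}, $H\le2^{m+1}K_1/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $m\ge1$, and consider a point where $t\rho\ge m2^mK_1$. By
Propositions \ref{adm} and \ref{induction}, there is $s$ with
$0\le s\le C\rho/m$ such that $\Rm+s\I$ is admissible and lies in $\K$.
By Lemma \ref{positive}, $Q(\Rm+s\I)\ge0$. Hence the least eigenvalue
of $Q(\Rm)$ is at least $-C_4\rho^2/m$. Since $\rho'\ge2\rho^2$, the
gauge $F=-\nu-C_4\rho/m$ satisfies $F'\le-C_4\rho^2/m$ at this point.
By Proposition \ref{step}(ii),
$$-\nu\le\frac{C_4\rho}{m}+\frac{C_53^m}{t}$$
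at all points and for all $m\ge1$.

If $-\nu t$ is large, let $m$ be the largest integer with
$2C_53^m\le-\nu t$. Then $m\ge\frac12\log(-\nu t)$, and therefore
$$\rho\ge\frac{m(-\nu)}{2C_4}\ge\frac{(-\nu)\log(-\nu t)}{4C_4}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{ancient}]
Suppose that $\nu<0$ at some point $(x,t)$. Apply Theorem \ref{main}
with $\Lambda=0$ to the flow started at time $t-\tau$. For large $\tau$
it gives $R(x,t)\ge C^{-1}(-\nu)\log(-\nu\tau)$. Letting
$\tau\to\infty$, we get a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
Let $q=\frac2{n-1}+\frac{c^2}n$ and
$$\Omega=\{S:\ \rho\ge0,\ |S|^2\le q|\Ric|^2\}.$$
By \eqref{dec}, the second inequality is equivalent to
$$|W|^2+\Big(\frac4{n-2}-q\Big)|\Ric^\circ|^2\le c^2\rho^2 .$$
The coefficient of $|\Ric^\circ|^2$ lies between $\frac1{n-2}$ and
$\frac4{n-2}$. So $\Omega$ is a closed convex $O(n)$-invariant cone
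which contains every tensor satisfying \eqref{init}. On $\Omega$ we
have $|W|\le c\rho$ and $|S^\circ|\le2c\rho$. Since $2c<\eta$ and
$\rho'\ge0$, Lemma \ref{rows}(i) shows that $\Omega$ is invariant under
the ODE. By Hamilton's maximum principle \cite{Ha86}, the curvature of
the flow stays in $\Omega$, and so Theorem \ref{main} applies. A
complete blow-up limit is an ancient solution with $|W|\le cR/n$, and
Corollary \ref{ancient} applies to it.
\end{proof}

\vskip 0.1cm\noindent{\bf Remark} We verify the statements about
examples made in the introduction.

(1) Let $j\le n/4$ and $p=n-j$. The cylinder $S^p\times\mathbb R^j$
satisfies
$$\frac{|\Rm^\circ|^2}{\rho^2}=2n^2\Big(\frac1{p(p-1)}-\frac1{n(n-1)}\Big)\le\frac{8j}{n-1}.$$
So it lies in the open convex cone $\{|S^\circ|<c\rho\}$ if
$8j<c^2(n-1)$. Hoelzel \cite{Ho} proved that if an open convex
$O(n)$-invariant cone contains the curvature tensor of
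$S^p\times\mathbb R^{n-p}$, $p\ge2$, then the existence of a metric with
curvature in that cone is preserved by surgeries of codimension at
least $p+1$. Here these are the surgeries on spheres of dimension less
than $j$. For large $n$ we may take $j\ge2$. Surgeries on $0$-spheres
and circles, starting from $S^n$, then realize every finitely presented
group. The manifold $S^2\times S^{n-2}$ also occurs, although it has no
metric of positive isotropic curvature \cite{MM}.

(2) Let $N^4$ be a closed Einstein manifold with $\Ric=g$ whose
curvature operator is not nonnegative, such as the Page metric. Give
$S^{n-4}$ the round metric with $\Ric=g$. On $N\times S^{n-4}$ we have
$R/n=1$ and $|W|^2\le\max|\Rm_N|^2+4$ for all $n\ge6$. This Einstein
manifold generates an ancient solution. So Corollary \ref{ancient} and
Theorem \ref{main} fail, in every dimension $n\ge6$, when $c$ is
replaced by a sufficiently large absolute constant.

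\begin{thebibliography}{99}

\bibitem{BW} C. B\"ohm and B. Wilking, \emph{Manifolds with positive
curvature operators are space forms}, Ann. of Math. (2) \textbf{167}
(2008), 1079--1097.

\bibitem{Br} S. Brendle, \emph{Ricci flow with surgery on manifolds
with positive isotropic curvature}, Ann. of Math. (2) \textbf{190}
(2019), 465--559.

\bibitem{BT} S. Brendle and R. Tsiamis, \emph{Ricci flow on manifolds
with positive isotropic curvature in all dimensions}, arXiv:2610.02325.

\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow},
J. Differential Geom. \textbf{82} (2009), 363--382.

\bibitem{Cho} J. H. Cho, \emph{Pinching cones for positive isotropic
curvature in dimensions seven and eight}, arXiv:2608.26598.

\bibitem{CL} J. H. Cho and Y. Li, \emph{Ancient solutions to the Ricci
flow with isotropic curvature conditions}, Math. Ann. \textbf{387}
(2023), 1009--1041.

\bibitem{Ha86} R. S. Hamilton, \emph{Four-manifolds with positive
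curvature operator}, J. Differential Geom. \textbf{24} (1986),
153--179.

\bibitem{Ha95} R. S. Hamilton, \emph{The formation of singularities in
the Ricci flow}, Surveys in Differential Geometry, Vol. II,
International Press, 1995, 7--136.

\bibitem{Ha97} R. S. Hamilton, \emph{Four-manifolds with positive
isotropic curvature}, Comm. Anal. Geom. \textbf{5} (1997), 1--92.

\bibitem{Ho} S. Hoelzel, \emph{Surgery stable curvature conditions},
Math. Ann. \textbf{365} (2016), 13--47.

\bibitem{Hu} G. Huisken, \emph{Ricci deformation of the metric on a
Riemannian manifold}, J. Differential Geom. \textbf{21} (1985), 47--62.

\bibitem{HS} G. Huisken and C. Sinestrari, \emph{Convexity estimates
for mean curvature flow and singularities of mean convex surfaces},
Acta Math. \textbf{183} (1999), 45--70.

\bibitem{Iv} T. Ivey, \emph{Ricci solitons on compact three-manifolds},
Differential Geom. Appl. \textbf{3} (1993), 301--307.

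\bibitem{MM} M. Micallef and J. D. Moore, \emph{Minimal two-spheres and
the topology of manifolds with positive curvature on totally isotropic
two-planes}, Ann. of Math. (2) \textbf{127} (1988), 199--227.

\bibitem{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow
and its geometric applications}, arXiv:math/0211159.

\bibitem{Wi} B. Wilking, \emph{Nonnegatively and positively curved
manifolds}, Surveys in Differential Geometry, Vol. XI, International
Press, 2007, 25--62.

\bibitem{Zh} Z.-H. Zhang, \emph{Gradient shrinking solitons with
vanishing Weyl tensor}, Pacific J. Math. \textbf{242} (2009), 189--200.

\end{thebibliography}

\end{document}
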